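# Hilbert irreducibility and Pisot's root theorem for almost all terms of a linear recurrence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Hilbert's irreducibility theorem holds with density one along every Zariski-dense cyclic subgroup of $\mathbb G_a\times\mathbb G_m^r$ over a number field, under the usual pull-back condition. As a consequence, the indices at which a linear recurrence is a $d$-th power form a finite union of arithmetic progressions, up to a set of density zero. No dominant root is assumed. We also remove the Generalized Riemann Hypothesis (GRH) from a theorem of Bary-Soroker, Garzoni and Matei.

## 1. Introduction

Let $K$ be a number field. A *recurrence* is a sequence $u(n)=\sum_i P_i(n)\beta_i^n$, $n\in\mathbb Z$, with $P_i\in\overline{\mathbb Q}[s]$ and with *roots* $\beta_i\in\overline{\mathbb Q}^\times$. We ask how often a polynomial whose coefficients are recurrences can factor over $K$ when no algebraic identity forces it to.

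Write $t=(t_1,\dots,t_r)$ and $t^m=(t_1^m,\dots,t_r^m)$. Following Zannier, we say that $f\in K[s,t^{\pm1},X]$ satisfies **(PB)** if $\deg_X f\ge1$ and $f(s,t^m,X)$ is irreducible in $\overline K(s,t)[X]$ for every $m\ge1$. This excludes examples such as $X^2-2^n$.

### Previous results

* Zannier [Z1] proved Pisot's $d$-th root conjecture: a recurrence that is a $d$-th power in $K$ for *all* large $n$ is the $d$-th power of a recurrence.
* Ferretti and Zannier [FZ, Theorem 1.2] extended this to all monic equations. They assume only that the set of soluble $n$ *meets every arithmetic progression*. They raise the problem of weakening this hypothesis to infinitely many $n$, and note that their method does not do so.
* Zannier [Z2] proved that, under (PB) and for multiplicatively independent $\alpha_i$, the polynomial $f(n,\alpha_1^n,\dots,\alpha_r^n,X)$ is irreducible for all $n$ in *some arithmetic progression*.
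* Finiteness of the exceptional set is known in special cases: for $f(a^n,X)$ by Dèbes [De], and under dominant root hypotheses by Corvaja and Zannier [CZ1, CZ2].
* Bary-Soroker, Garzoni and Matei [BGM] proved, *assuming GRH*, that $f(a_1^{n_1},\dots,a_r^{n_r},X)$ is irreducible for almost all $(n_1,\dots,n_r)$. Their exponents vary independently, so this says nothing about the cyclic case $n_1=\dots=n_r$.

For general recurrences, these results show that every progression contains a subprogression free of exceptions. That does not force density zero: the set of squarefree numbers has the same property. To my knowledge the density problem has remained open. We settle it.

### New results

Call $S\subset\mathbb Z$ **sparse** if, for every $\theta<1/3$,
$$\#(S\cap I)\ll_{S,\theta} N\exp\big(-(\log N)^{\theta}\big)$$
for all intervals $I$ of $N\ge2$ consecutive integers. A sparse set has upper Banach density zero, and it contains a zero proportion of the primes.

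**Theorem 1.** *Let $\alpha_1,\dots,\alpha_r\in K^\times$ be multiplicatively independent, and let $f\in K[s,t^{\pm1},X]$ satisfy (PB). Then $f(n,\alpha_1^n,\dots,\alpha_r^n,X)$ is irreducible over $K$, of degree $\deg_Xf$, for all $n$ outside a sparse set.*

**Theorem 2.** *Let $P_n(X)=X^d+u_1(n)X^{d-1}+\dots+u_d(n)$, where the $u_i$ are arbitrary $K$-valued recurrences. There is an $m\ge1$ such that, for each $0\le b<m$, there is an identity*
$$P_{b+mn}(X)=\prod_i Q_{i,n}(X)\qquad(n\in\mathbb Z).$$
*Here each $Q_{i,n}$ is monic of fixed degree, its coefficients are $K$-valued recurrences in $n$, and it is irreducible over $K$ for all $n$ outside a sparse set.*

**Corollary 3.** *The set of $n$ for which $P_n$ has a root in $K$ is the union of a sparse set and finitely many (possibly no) arithmetic progressions. On each progression a root is given by a $K$-valued recurrence.*

*In particular, suppose that a $K$-valued recurrence is a $d$-th power in $K$ on a set that is not sparse, for instance a set of positive upper density. Then on some progression it is the $d$-th power of a $K$-valued recurrence.*

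**Theorem 4.** *Let $f\in K[t^{\pm1},X]$ satisfy (PB), and let $a_1,\dots,a_r\in K^\times$ not be roots of unity. Then, unconditionally, $f(a_1^{n_1},\dots,a_r^{n_r},X)$ is irreducible over $K$ for a set of $(n_1,\dots,n_r)\in\mathbb Z^r$ of density one.*

For example, consider
$$u(n)=(8+i)^n+(8-i)^n+(2+i)^n+(2-i)^n,$$
a test case that I recall from the work of Corvaja and Zannier. Since $8+i=(2-i)(3+2i)$, its four roots are multiplicatively independent, and at no place is one of them strictly largest. The polynomial $X^d-(t_1+t_2+t_3+t_4)$ satisfies (PB) by Eisenstein's criterion. So, for each $d\ge2$, $u(n)$ is a $d$-th power only on a sparse set.

The exceptional set in Theorem 1 can be infinite, as $X^2-n$ shows. One expects it to be finite when $f$ does not involve $s$. That stronger statement is not proved here.

### The method

The strategy comes from the work of Arias-de-Reyna, Gajda and Petersen on the Geyer–Jarden conjecture [AGP]. They have one event of probability about $1/\ell$ for each prime $\ell$, so the probabilities have divergent sum. The events are correlated through a common abelian quotient. They shrink the events to subsets that treat all fibres of this quotient alike. This makes the events independent while keeping the sum divergent, and the Borel–Cantelli lemma applies.

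We use this idea on the exponent $n$. A Frobenius class that occurs modulo $p$ at one exponent $j$ occurs again for a positive proportion of the $n\equiv j\pmod{p-1}$. This is an event of probability about $1/p$. These events are correlated through the common factors of the numbers $p-1$. So we work in each fibre of $\mathbb Z\to\mathbb Z/w$, for a fixed $w$, and keep only primes for which $(p-1)/w$ has no small prime factor. A quantitative Borel–Cantelli argument then spreads one progression of good $j$ to almost all $n$. The argument needs no lower bound for multiplicative orders modulo $p$, which is where [BGM] uses GRH.

Primes with such a restriction on $p-1$ appear in [FZ], and primes with small $\gcd(p-1,p'-1)$ appear in [BGM]. Our weight in §4 is a product of Selberg squares. Theorem 4 has a separate, shorter proof, based on Lemma 6 and an argument of Erdős and Murty.

## 2. Covers and witnesses

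Put $\xi_n=(n,\alpha_1^n,\dots,\alpha_r^n)$ and $\mathcal K_\infty=\bigcup_m\overline K(s,t^{1/m})$. Condition (PB) says that $f$ is irreducible over $\mathcal K_\infty$.

Let $\mathcal M$ be the splitting field of $f$ over $K(s,t)$. Then $\mathcal M\cap\mathcal K_\infty\subset K'(s,t^{1/m})$ for some $m$ and some finite extension $K'/K$. Replace $f$ by $f(s,t^m,X)$, each $\alpha_i$ by an $m$-th root, and $K$ by the field generated by $K'$ and these roots. It suffices to prove Theorem 1 for the new data. We may therefore assume:

> $\mathcal M$ is linearly disjoint from $\mathcal K_\infty$ over $K(s,t)$, and $\Gamma=\operatorname{Gal}(\mathcal M/K(s,t))$ is transitive on the roots of $f$.

Put $g=|\Gamma|$. Choose an integer $Q\ge1$, divisible by the discriminant of $K$, such that the $\alpha_i$ are units of $\mathcal O=\mathcal O_K[1/Q]$. After enlarging $Q$, there is a nonzero $\Delta\in\mathcal O[s,t^{\pm1}]$ such that $\mathcal M$ is the function field of a finite étale $\Gamma$-torsor
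$$V\to U=\operatorname{Spec}\mathcal O[s,t^{\pm1},\Delta^{-1}].$$
We arrange that the leading coefficient of $f$ is a unit on $U$, and that the roots of $f$ are regular functions on $V$ whose differences are units. By the Skolem–Mahler–Lech theorem, $\Delta(\xi_n)=0$ for only finitely many $n$. This proves Theorem 1 if $g=1$, so assume $g\ge2$.

A point $u\in U(k)$ over a field $k$ gives a homomorphism $\rho_u$ from the absolute Galois group $G_k$ to $\Gamma$, defined up to conjugacy. If $k=K$ and $\rho_u$ is surjective, then $f(u,X)$ is irreducible of full degree. If $k$ is finite, let $\operatorname{Fr}(u)$ be the conjugacy class of the image of Frobenius.

Let $C$ be a conjugacy class of $\Gamma$, and let $u\in\mathcal O\times(\mathcal O^\times)^r$. A prime $\mathfrak p$ of $\mathcal O$ is a **$C$-witness** for $u$ if
$$\Delta(u)\notin\mathfrak p\qquad\text{and}\qquad\operatorname{Fr}(u\bmod\mathfrak p)=C.$$
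In that case the image of $\rho_u$ meets $C$. No proper subgroup of a finite group meets every conjugacy class. So Theorem 1 reduces to the following assertion.

$$\text{For each } C,\text{ the set of } n \text{ such that } \xi_n \text{ has no } C\text{-witness is sparse.}\tag{$*$}$$

Our starting point is the following known result (compare [Z2]).

**Lemma 5.** *Let $K_1/K$ be finite. Every class $b\bmod w$ contains an infinite progression of positive integers $j$ with $\Delta(\xi_j)\ne0$ and $\rho_{\xi_j}(G_{K_1})=\Gamma$.*

*Proof.* We use [FZ, Theorem 1.2]: if a monic equation whose coefficients are recurrences over a number field has a root in that field for some index in each progression of $\mathbb N$, then some recurrence satisfies it identically.

For each proper subgroup $\Gamma'<\Gamma$, choose a primitive element of $\mathcal M^{\Gamma'}$ that is integral over $K[s,t^{\pm1}]$. Let $G(s,t,X)$ be the product of their minimal polynomials. By linear disjointness, $G$ has no root in $\mathcal K_\infty$. If $\Delta(\xi_j)\ne0$ and $\rho_{\xi_j}(G_{K_1})\neq\Gamma$, then $G(\xi_j,X)$ has a root in $K_1$. So it suffices to show that no recurrence $v$ satisfies $G(\xi_{b+wn},v(n))=0$ identically.

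Suppose that $v$ does. Let $\Lambda$ be the group generated by the $\alpha_i$ and the roots of $v$, and choose $h\ge 1$ such that $\Lambda^h$ is free. Replace $n$ by $hn$. The identity then holds in the ring of recurrences with roots in $\Lambda^h$, which is the group ring $\overline K[n][\Lambda^h]$.

The substitution $(s,t)\mapsto\xi_{b+whn}$ embeds $\overline K(s,t)$ in the fraction field of this ring. The saturation of $\langle\alpha_1^{wh},\dots,\alpha_r^{wh}\rangle$ is a direct factor of $\Lambda^h$. Hence the fraction field is purely transcendental over an extension of $\overline K(s,t)$ generated by roots of monomials in $t$. Thus $G$ has a root in $\mathcal K_\infty$, a contradiction. ∎

The next lemma spreads a Frobenius class along a line.

**Lemma 6.** *Let $p>g$ be prime. Let $U_0\subset\mathbb A^1_{\mathbb F_p}$ be the complement of the zeros of a nonzero polynomial of degree at most $e$. Suppose that $U_0$ carries a $\Gamma$-torsor and that $v\in U_0(\mathbb F_p)$ has Frobenius class $C$. The following hold with a constant $A=A(g,e)$.*

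*(a) At least $p/g-A\sqrt p$ points of $U_0(\mathbb F_p)$ have class $C$.*

*(b) Suppose that $0\notin U_0$, that $H\le\mathbb F_p^\times$, and that $u/v$ is a $g!$-th power in $\mathbb F_p^\times$. Then at least $|H|/g-A\sqrt p$ points of $U_0(\mathbb F_p)\cap uH$ have class $C$.*

*Proof.* Consider the scheme of isomorphisms between the given torsor and the constant torsor defined by its fibre at $v$. It is finite étale of degree $g$ over $U_0$. It has a rational point above $v'\in U_0(\mathbb F_p)$ exactly when $\operatorname{Fr}(v')=C$.

Let $V'$ be a connected component containing a rational point above $v$. It is a smooth, geometrically connected curve. The cover is tame, so by Riemann–Hurwitz the genus and the number of punctures of $V'$ are $O_{g,e}(1)$. Weil's bound gives $\#V'(\mathbb F_p)=p+O(\sqrt p)$, which proves (a).

For (b), let $t$ be the coordinate on $U_0$ and let $k=[\mathbb F_p^\times:H]$. Then
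$$\#\{y\in V'(\mathbb F_p):t(y)\in uH\}=\frac1k\sum_{\chi^k=1}\ \sum_{y\in V'(\mathbb F_p)}\chi(t(y)/u).$$
Let $\chi$ have order $k'$. If $t$ is not a $k'$-th power in $\overline{\mathbb F}_p(V')$, the inner sum is $O_{g,e}(\sqrt p)$ by Weil's bound.

Otherwise $k'$ divides the degree of $t$ on $V'$, so $k'\mid g!$. By Hilbert 90, $t=c\phi^{k'}$ with $c\in\mathbb F_p^\times$ and $\phi\in\mathbb F_p(V')$. Thus $\chi(t(y))$ is constant, equal to $\chi(v)=\chi(u)$, and the inner sum is $\#V'(\mathbb F_p)$.

The trivial character is of the second kind, so the count is at least $p/k-O(\sqrt p)$. Dividing by $g$ gives (b). ∎

## 3. A supply of primes

Fix $C$ and $0<\varepsilon<1/10$. Put $n_0=g[K:\mathbb Q]$ and $y=2n_0^2$. The letters $p$ and $\ell$ denote primes.

Choose a prime $p_0>y$ that splits completely in $K$. Let $w$ be the largest divisor of $p_0-1$ composed of primes at most $y$, and put $W=w\prod_{\ell\le y}\ell$. The Frobenius at a prime above $p_0$ is an element $\tau\in\operatorname{Gal}(K(\zeta_W)/K)$ with $\tau\zeta_W=\zeta_W^{p_0}$. If $p\equiv p_0\pmod W$, then
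$$m_p=(p-1)/w$$
is an integer with no prime factor at most $y$.

Implied constants may depend on all these fixed data. For large $x$ put
$$\mathcal L=\log x,\qquad z=\exp(\sqrt{\mathcal L}).$$
Call a positive integer *rough* if it has no prime factor below $z$. Let
$$\mathcal P=\{p\in(x,x^2]:\ p\equiv p_0 \pmod W,\ m_p\text{ rough}\}.$$
For a Galois extension $F/K$ with group $\Gamma$, let $\mathcal P(F)$ be the set of $p\in\mathcal P$ such that $K$ has a prime of norm $p$, unramified in $F$, with Frobenius class $C$. Write $D_F$ for the absolute value of the discriminant of $F$.

**Proposition 7.** *There are primes $\ell_x$, tending to infinity with $x$, such that the following holds for all large $x$. Let $F/K$ be Galois with group $\Gamma$. Suppose that*

* *$F\cap K(\zeta_W)=K$,*
* *$\ell_x\nmid D_F$,*
* *$\log D_F\le\mathcal L^{1-\varepsilon}$.*

*Then, uniformly in $F$,*
$$\sum_{p\in\mathcal P(F)}\frac1p\gg\mathcal L^{-1/2}.$$

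The proof uses the Bombieri–Vinogradov theorem and the following four results.

**Thorner–Zaman** [TZ, Theorem 1.4]. Let $F'/E$ be a nontrivial abelian extension of number fields, and let $n_E=[E:\mathbb Q]$. Let $\mathcal Q$ be the largest norm of the conductor of one of its characters, and put $R=D_E\mathcal Q\,n_E^{n_E}$. For $Y\ge R^{c_1}$, the number of unramified primes of $E$ of norm at most $Y$ with a given Frobenius is
$$\frac{\operatorname{Li}(Y)-\vartheta\operatorname{Li}(Y^\beta)}{[F':E]}\Big(1+O\big(e^{-c_2\log Y/\log R}+e^{-\sqrt{c_2\log Y/n_E}}\big)\Big).$$
The constants are absolute and $\vartheta\in\{0,\pm1\}$. If $\vartheta\ne0$, then $\beta\in(1/2,1)$ is a zero of $L(s,\chi)$ for a real character $\chi$ of $\operatorname{Gal}(F'/E)$.

**Stark** [St, Lemma 8]. Let $E'$ be a number field of degree $n>1$. A real zero of $\zeta_{E'}$ in $[1-(4\,n!\log D_{E'})^{-1},1)$ is a zero of the zeta function of a quadratic subfield of $E'$.

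**Landau–Page** [Da, Chapter 14]. There is an absolute $c>0$ such that, for $R\ge3$, at most one quadratic field with discriminant at most $R$ in absolute value has a zeta function vanishing in $(1-c/\log R,1)$.

**Fundamental lemma of the sieve** [IK, Lemma 6.3]. Let $P$ be a product of distinct odd primes below $z$. Suppose that a finite sequence of integers has $M/\varphi(d)+r_d$ terms divisible by $d$, for each $d\mid P$. For large $\nu$, the number of terms coprime to $P$ is
$$M\big(1+O(e^{-\nu})\big)\prod_{\ell\mid P}\Big(1-\frac1{\ell-1}\Big)+O\Big(\sum_{d\mid P,\ d\le z^\nu}|r_d|\Big).$$

*Proof of Proposition 7.*

**Step 1: the prime $\ell_x$.** By Landau–Page, at most one quadratic field $k_x$ has $\log D_{k_x}\le\mathcal L^{1-\varepsilon/2}$ and a real zero greater than $1-\mathcal L^{-1+\varepsilon/4}$. If it exists, let $\ell_x$ be the largest prime factor of $D_{k_x}$. Otherwise let $\ell_x$ be any prime above $x$.

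A fixed field equals $k_x$ only for bounded $x$. Also, only finitely many quadratic fields are unramified outside a given finite set. Hence $\ell_x\to\infty$, and we may assume $\ell_x>y$.

**Step 2: cyclotomic subfields.** Consider the Dirichlet characters belonging to the largest subfield of $F$ that is abelian over $\mathbb Q$. For each one whose conductor has a prime factor above $y$, select such a prime. Let $\mathcal R$ consist of the selected primes and $\ell_x$. Then $|\mathcal R|\le n_0$. Put
$$P=\prod_{y<\ell<z,\ \ell\notin\mathcal R}\ell,\qquad \Pi=\prod_{\ell\mid P}\Big(1-\frac1{\ell-1}\Big)\gg\mathcal L^{-1/2}.$$

Let $d\mid P$. If one of these characters has conductor dividing $Wd$, then by construction its conductor divides $W$. So $F\cap\mathbb Q(\zeta_{Wd})=F\cap\mathbb Q(\zeta_W)$, and therefore
$$[F(\zeta_{Wd}):F(\zeta_W)]=\varphi(d).\tag{1}$$

**Step 3: counting in progressions.** Choose $\sigma\in C$ and put $E=F^{\langle\sigma\rangle}$. Since $F\cap K(\zeta_W)=K$, the pair $(\sigma,\tau)$ defines an element $\gamma\in\operatorname{Gal}(F(\zeta_W)/E)$. For $d\mid P$, the extension $F(\zeta_{Wd})/E$ is abelian. By (1), $\gamma$ has a unique extension to it that fixes $\zeta_d$.

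Put $\nu=\mathcal L^{1/4}$ and let $d\le z^\nu$. Each character of $F(\zeta_{Wd})/E$ is the product of a character of $F/E$ and one of $E(\zeta_{Wd})/E$. So $\mathcal Q\le D_F(Wd)^{n_0}$, and $\log R\ll\mathcal L^{1-\varepsilon}$ in the Thorner–Zaman theorem.

We claim that its zero $\beta$, if present, is at most $1-\mathcal L^{-1+\varepsilon/4}$. The character $\chi$ cuts out a field $E'\subset F(\zeta_{Wd})$ with
$$[E':\mathbb Q]\le2n_0,\qquad\log D_{E'}\ll\mathcal L^{1-\varepsilon},\qquad\zeta_{E'}(\beta)=0.$$
If $\beta$ were larger, Stark's lemma would show that $k_x$ exists and lies in $E'$. This is impossible, because $F(\zeta_{Wd})$ is unramified at $\ell_x$.

Let $x\le Y\le x^2/2$ and $M=\operatorname{Li}(2Y)-\operatorname{Li}(Y)$. Consider the primes $\mathfrak q$ of $E$ of prime norm $p\in(Y,2Y]$ with Frobenius $\gamma$. For each of them, $p\equiv p_0\pmod W$, and the prime of $K$ below $\mathfrak q$ has norm $p$ and class $C$. By Thorner–Zaman, the number of them with $d\mid p-1$ is
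$$\frac{M}{[F(\zeta_W):E]\,\varphi(d)}\Big(1+O\big(e^{-\mathcal L^{\varepsilon/5}}\big)\Big)\qquad(d\mid P,\ d\le z^\nu).$$
The $O(\sqrt Y)$ primes of higher degree are absorbed in the error, since $d=Y^{o(1)}$.

**Step 4: sieving.** We have $\sum_{d\le z^\nu}1/\varphi(d)\ll\mathcal L$. So the fundamental lemma gives $(1+o(1))M\Pi/[F(\zeta_W):E]$ such primes $\mathfrak q$ with $\gcd(p-1,P)=1$. Each $p$ lies below at most $[E:\mathbb Q]$ of them. They therefore give at least
$$(1+o(1))\frac{M\Pi}{n_0\varphi(W)}\tag{2}$$
distinct primes $p$.

We now discard those with $\ell\mid p-1$ for some $\ell\in\mathcal R$ below $z$. Fix such an $\ell$. By Bombieri–Vinogradov and the fundamental lemma, the number of all primes $p\in(Y,2Y]$ with $p\equiv p_0\pmod W$, $\ell\mid p-1$ and $\gcd(p-1,P)=1$ is
$$(1+o(1))\frac{M\Pi}{\varphi(W)(\ell-1)}+O(Y\mathcal L^{-3}).$$
Since $|\mathcal R|\le n_0$ and $\ell-1\ge2n_0^2$, we discard at most $\frac12+o(1)$ times the quantity (2).

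The remaining $\gg Y\mathcal L^{-3/2}$ primes lie in $\mathcal P(F)$. Summing over $\gg\mathcal L$ dyadic intervals proves the proposition. ∎

We also need to bound the correlations. Brackets denote least common multiples.

**Lemma 8.** *We have*
$$T_1:=\sum_{p\in\mathcal P}\frac1{m_p}\ll\frac{\log\mathcal L}{\sqrt{\mathcal L}},\qquad T_2:=\sum_{p,p'\in\mathcal P}\frac1{[m_p,m_{p'}]}\ll\frac{(\log\mathcal L)^2}{\sqrt{\mathcal L}}.$$

*Proof.* Let $\sum^\flat$ denote a sum over rough integers. Mertens' theorem gives
$$\sum\nolimits^\flat_{v\le x^2}\frac1v\ll\sqrt{\mathcal L}.\tag{3}$$

Let $k\in\{1,2\}$, and let $b_1,\dots,b_k\le x^2$ be distinct positive integers. We claim that
$$\sum\nolimits^\flat_{\substack{x^{1/3}<v\le x^2\\ \text{all }b_iv+1\text{ prime}}}\frac1v\ll\mathcal L^{1/2-k}(\log\mathcal L)^k.\tag{4}$$
Put $B=b_1$ if $k=1$, and $B=b_1b_2|b_1-b_2|$ if $k=2$. The integers $v$ in (4) avoid $0$ modulo each prime below $z$. They also avoid $k$ nonzero classes modulo each prime $\ell<x^{1/30}$ that does not divide $B$. The upper bound sieve [HR, Theorem 2.2] bounds their number in $(Y,2Y]$, for $Y\ge x^{1/3}$, by
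$$O\Big(\frac{Y}{\mathcal L^k\log z}\Big(\frac B{\varphi(B)}\Big)^k\Big).$$
Since $B/\varphi(B)\ll\log\mathcal L$, dyadic summation gives (4).

Taking $k=1$ and $b_1=w$ bounds $T_1$, and hence the terms of $T_2$ with $p=p'$. For $p\ne p'$, write $m_p=de$ and $m_{p'}=de'$, where $d=\gcd(m_p,m_{p'})$. Then $d,e,e'$ are rough, $e\ne e'$, and the summand is $1/(dee')$.

If $d>\sqrt x$, sum over $d$ by (4) with $b_1=we$ and $b_2=we'$. Then sum over $e$ and $e'$ by (3). The total is $O(\mathcal L^{-3/2}(\log\mathcal L)^2\cdot\mathcal L)$.

If $d\le\sqrt x$, then $e,e'>x^{1/3}$. Sum over each of $e$ and $e'$ by (4) with $k=1$ and $b_1=wd$. Then sum over $d$ by (3). The total is $O(\mathcal L^{-1}(\log\mathcal L)^2\cdot\sqrt{\mathcal L})$. ∎

## 4. A quantitative Borel–Cantelli lemma

Put $J=\lceil\sqrt{\mathcal L}\,\rceil$ and $k=\lfloor\mathcal L^{1/2-2\varepsilon}\rfloor$.

**Proposition 9.** *Fix $\kappa>0$ and let $x$ be large. Let $\mathcal J_1,\dots,\mathcal J_k$ be disjoint sets of $J$ integers each, contained in $[1,\mathcal L]$. For each $j$ in their union, let $\mathcal P_j\subset\mathcal P$ satisfy $\sum_{p\in\mathcal P_j}1/p\ge\kappa\mathcal L^{-1/2}$. For each $p\in\mathcal P_j$, let $B_{j,p}\subset\mathbb F_p$ have at least $\kappa p$ elements. Put*
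$$A_{j,p}=\{n\in\mathbb Z:\ n\equiv j \pmod{m_p},\ \ (n\bmod p)\in B_{j,p}\}.$$
*Then in any interval of $N$ integers, the number of integers lying in no $A_{j,p}$ is*
$$\ll N\exp(-\mathcal L^{1/2-3\varepsilon})+x^{13k}.$$

*Proof.* Write $\mathbb P$ for the density of a periodic set, and $\mathbb E$ for the mean of a periodic function. Put $A^*_{j,p}=j+m_p\mathbb Z$, which contains $A_{j,p}$. For a finite list $\omega$ of pairs $(j,p)$, let $A_\omega$ and $A^*_\omega$ be the corresponding intersections.

If no index $j$ occurs in two of the lists $\omega_1,\omega_2,\dots$, then
$$\mathbb P\Big(\bigcap_iA^*_{\omega_i}\Big)\le\prod_i\mathbb P(A^*_{\omega_i}).\tag{5}$$
Indeed, suppose that pairs $(j,p)$ and $(j',p')$ from different lists have a prime $\ell$ dividing both $m_p$ and $m_{p'}$. Then $\ell\ge z>|j-j'|>0$, so the intersection is empty. If there are no such pairs, equality holds by the Chinese remainder theorem.

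**Step 1: one block.** Let
$$Z_i=\sum_{j\in\mathcal J_i}\sum_{p\in\mathcal P_j}1_{A_{j,p}},\qquad Z_i^*=\sum_{j\in\mathcal J_i}\sum_{p\in\mathcal P_j}1_{A^*_{j,p}}.$$
Since $\mathbb P(A_{j,p})\ge\kappa/m_p$, we have $\mathbb EZ_i\ge\kappa^2$. By (5) and Lemma 8,
$$\mathbb EZ_i^2\le\mathbb E(Z_i^*)^2\le JT_2+(JT_1)^2\ll(\log\mathcal L)^2.$$
Take $\lambda=(\log\mathcal L)^{-3}$. For large $x$ we obtain
$$\mathbb E(1-\lambda Z_i)^2\le1-\kappa^2\lambda,\qquad\mathbb E(1+\lambda Z_i^*)^2\le2.\tag{6}$$

The function
$$\Phi=\prod_{i=1}^k(1-\lambda Z_i)^2$$
is nonnegative, and it equals $1$ at every integer that lies in no $A_{j,p}$. So it suffices to bound its sum over an interval.

**Step 2: the blocks are almost independent.** Expand
$$(1-\lambda Z_i)^2=\sum_{\omega\in\Omega_i}c_\omega1_{A_\omega}.$$
Here $\Omega_i$ consists of the lists of length $0$, $1$ or $2$ from the $i$-th block, and $c_\omega$ is $1$, $-2\lambda$ or $\lambda^2$ respectively. By (6),
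$$\sum_{\omega\in\Omega_i}|c_\omega|\,\mathbb P(A_\omega^*)\le2.\tag{7}$$

Let $q_\omega$ be the least common multiple of the numbers $pm_p$ occurring in $\omega$. It is rough, it is at most $x^8$, and it is a period of $A_\omega$. We claim that, for each prime $\ell\ge z$,
$$\sum_{\omega\in\Omega_i,\ \ell\mid q_\omega}|c_\omega|\,\mathbb P(A^*_\omega)\ll\mathcal L^4\ell^{-3/4}.\tag{8}$$

A list involving the primes $p,p'$ contributes at most $1/[m_p,m_{p'}]$, where we take $p=p'$ for a list of length one. Each pair $p,p'$ occurs in $O(J^2)=O(\mathcal L)$ lists. The sum of $1/[m_p,m_{p'}]$ over pairs with $\ell\mid m_pm_{p'}$ is at most
$$\sum_{d,e,e'\le x^2,\ \ell\mid dee'}\frac1{dee'}\ll\frac{\mathcal L^3}\ell.$$
The sum over pairs with $p=\ell$ or $p'=\ell$ is at most
$$2\sum_{d\mid m_\ell}\sum_{e'\le x^2}\frac1{m_\ell e'}\ll\mathcal L\,\ell^{-3/4},$$
by the divisor bound. This proves (8).

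Now expand $\mathbb E\Phi-\prod_i\mathbb E(1-\lambda Z_i)^2$ as a sum over tuples $(\omega_1,\dots,\omega_k)$. A tuple with pairwise coprime $q_{\omega_i}$ contributes zero. For every tuple, both $\mathbb P(\bigcap A_{\omega_i})$ and $\prod\mathbb P(A_{\omega_i})$ lie between $0$ and $\prod\mathbb P(A^*_{\omega_i})$, by (5).

Each tuple that contributes has two positions whose periods share a prime $\ell\ge z$. Apply (8) in these two positions and (7) in the others. This gives
$$\Big|\mathbb E\Phi-\prod_i\mathbb E(1-\lambda Z_i)^2\Big|\ll k^22^k\mathcal L^8\sum_{\ell\ge z}\ell^{-3/2}\ll z^{-1/3},$$
since $k=o(\log z)$. By (6),
$$\mathbb E\Phi\ll e^{-\kappa^2\lambda k}+z^{-1/3}\ll\exp(-\mathcal L^{1/2-3\varepsilon}).$$

**Step 3: passing to an interval.** The expansion of $\Phi$ has at most $x^{5k}$ terms. Each is bounded by $1$ in absolute value and has period at most $x^{8k}$. So the sum of $\Phi$ over $N$ consecutive integers is $N\,\mathbb E\Phi+O(x^{13k})$. ∎

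## 5. Proof of Theorem 1

We prove $(*)$ in each class $b\bmod w$. Apply Lemma 5 with $K_1=K(\zeta_W)$ to obtain a progression $\mathcal J=\{j_0+hn:n\ge0\}$ in this class. For $j\in\mathcal J$, let $F_j$ be the field cut out by $\rho_{\xi_j}$. Then $\operatorname{Gal}(F_j/K)=\Gamma$ and $F_j\cap K(\zeta_W)=K$.

**Discriminants.** Put
$$\delta(j)=N_{K/\mathbb Q}\Delta(\xi_j)\in\mathbb Z[1/Q]\setminus\{0\}.$$
Its numerator is $e^{O(j)}$. Since $V\to U$ is étale, $F_j$ is unramified at all primes dividing neither $Q$ nor this numerator. The exponent of a prime in the discriminant of a field of degree $n_0$ is bounded in terms of $n_0$. Hence
$$\log D_{F_j}\ll j.\tag{9}$$

**Avoiding $\ell_x$.** The sequence $n\mapsto\delta(j_0+hn)$ is a recurrence whose roots, together with their inverses, are integral over $\mathbb Z[1/Q]$. It therefore satisfies a monic linear recurrence relation over $\mathbb Z[1/Q]$, of some order $e$, whose constant coefficient is a unit.

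If a prime $\ell\nmid Q$ divides $e$ consecutive terms, then running the relation backwards shows that it divides $\delta(j_0)$. Since $\ell_x\to\infty$, this does not happen for $\ell=\ell_x$ when $x$ is large. So among any $e$ consecutive members of $\mathcal J$ there is a $j$ with $\ell_x\nmid D_{F_j}$.

We can thus choose $kJ$ members of $\mathcal J$, all of size $O(\mathcal L^{1-2\varepsilon})$, with $\ell_x\nmid D_{F_j}$. Divide them into $k$ blocks of size $J$. By (9), Proposition 7 applies to each $F_j$. Put $\mathcal P_j=\mathcal P(F_j)$.

**The events.** For $p\in\mathcal P_j$, choose a prime $\mathfrak p$ of $K$ of norm $p$ with class $C$ in $F_j$. Since $p>x$, the prime $p$ exceeds both $Q$ and the absolute value of the numerator of $\delta(j)$. So $\mathfrak p$ is a $C$-witness for $\xi_j$. Working modulo $\mathfrak p$, put
$$B_{j,p}=\{s\in\mathbb F_p:\ \Delta(s,\alpha^j)\ne0,\ \operatorname{Fr}(s,\alpha^j)=C\}.$$
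This set contains $j\bmod p$. By Lemma 6(a), it has at least $p/(2g)$ elements.

Suppose that $n\equiv b\pmod w$ and $n\in A_{j,p}$. Then $n\equiv j$ modulo both $w$ and $m_p$. These are coprime, so $n\equiv j\pmod{p-1}$. Hence $\alpha^n\equiv\alpha^j\pmod{\mathfrak p}$, and $\mathfrak p$ is a $C$-witness for $\xi_n$.

**Conclusion.** Given a large $N$, choose $x$ with $\mathcal L=(\log N)^{2/3}$. Then
$$x^{13k}\le\exp(13\mathcal L^{3/2-2\varepsilon})=N^{o(1)}.$$
By Proposition 9, any interval of $N$ integers contains
$$\ll N\exp\big(-(\log N)^{1/3-2\varepsilon}\big)$$
integers $n\equiv b\pmod w$ for which $\xi_n$ has no $C$-witness. Sum over $b$. Since $\varepsilon$ can be taken arbitrarily small, this proves $(*)$ and Theorem 1. ∎

## 6. Proofs of Theorem 2 and Corollary 3

We may split $\mathbb Z$ into residue classes finitely many times, because finite unions and the maps $n\mapsto b+mn$ preserve sparseness. So assume that the roots of the $u_i$ generate a free abelian group, with basis $\alpha_1,\dots,\alpha_r$. Then $P_n(X)=f(\xi_n,X)$ for a monic $f\in\overline K[s,t^{\pm1}][X]$.

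The monic irreducible factors of $f$ over $\mathcal K_\infty$ have coefficients in $\overline K[s,t^{\pm1/m}]$ for some $m$, since these rings are integrally closed. After replacing the $\alpha_i$ by $m$-th roots, we obtain
$$P_n=\prod_iR_{i,n},\qquad R_{i,n}(X)=f_i(\xi_n,X).$$
Here the $f_i$ are monic and satisfy (PB), and all data lie in a finite Galois extension $K'/K$. By Theorem 1, all $R_{i,n}$ are irreducible over $K'$ for $n$ outside a sparse set $S$.

For $\sigma\in\operatorname{Gal}(K'/K)$, the coefficients of $\sigma R_{i,n}-R_{i',n}$ are recurrences. By Skolem–Mahler–Lech, we can split into classes on which each equation $\sigma R_{i,n}=R_{i',n}$ holds either always or only finitely often. Add these finitely many indices to $S$, and fix a class.

At any $n\notin S$ in this class, unique factorization shows that $\operatorname{Gal}(K'/K)$ permutes the multiset $\{R_{i,n}\}_i$. Hence it permutes the multiset of sequences $n\mapsto R_{i,n}$ on the class. Partition this multiset into orbits.

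The product over one orbit has $K$-valued recurrences as coefficients. For $n\notin S$, it is the product of the distinct conjugates of an irreducible polynomial over $K'$, so it is irreducible over $K$. This proves Theorem 2.

If one of these products is linear, it gives a root on the whole class. Otherwise $P_n$ has no root in $K$ for $n\notin S$ in the class. This proves the first part of Corollary 3. The second part is the case $P_n=X^d-u(n)$. ∎

## 7. Proof of Theorem 4

Make the reduction at the start of §2, omitting the variable $s$. The construction of $V\to U$ and the definition of witnesses do not use multiplicative independence. Write $a^{\mathbf n}=(a_1^{n_1},\dots,a_r^{n_r})$, and fix a class $C$.

**Claim.** *Every coset $\mathbf b+M\mathbb Z^r$ contains a periodic subset of relative density at least $(2g)^{-r}$ on which $a^{\mathbf n}$ has a $C$-witness.*

The claim implies the theorem. Apply it to $\mathbb Z^r$, split the complement of the resulting subset into finitely many cosets, and repeat. After $h$ rounds, the $\mathbf n$ with no $C$-witness lie in a periodic set of density at most $(1-(2g)^{-r})^h$. So they have density zero, and there are only finitely many classes $C$.

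*Proof of the claim.* We first show that, for every $A'$, there are infinitely many primes $\mathfrak p$ of prime norm $p$ for which all the groups
$$H_i=\langle a_i^M\bmod\mathfrak p\rangle$$
have order greater than $A'\sqrt p$. The argument is that of Erdős and Murty [EM].

There are $(1+o(1))Y/\log Y$ primes of $K$ of prime norm at most $Y$. Put $Y_0=\sqrt Y/\log Y$. The primes with $|H_i|\le Y_0$ divide $\prod_{h\le Y_0}(a_i^{Mh}-1)$. This is a nonzero number of logarithmic height $O(Y_0^2)$, so there are $O(Y/\log^2Y)$ of them.

If $Y_0<|H_i|\le A'\sqrt Y$, then $p-1$ has a divisor in $(Y_0,A'\sqrt Y]$. Only $o(Y/\log Y)$ primes $p\le Y$ have this property ([EM]; see also [Fo, Theorems 1 and 6]). This proves the assertion about the $H_i$.

Now put $u=a^{\mathbf b}$. By linear disjointness from $\mathcal K_\infty$, the pull-back of $V$ along $t\mapsto ut^{g!}$ is geometrically irreducible over $K$. It remains so modulo all but finitely many primes. Apply the Lang–Weil estimate to its twist by an element of $C$. For every $\mathfrak p$ of sufficiently large prime norm $p$, this gives a point $v\in U(\mathbb F_p)$ such that $\operatorname{Fr}(v)=C$ and each $u_i/v_i$ is a $g!$-th power.

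Choose such a $\mathfrak p$ with all $|H_i|\ge2gA\sqrt p$. Here $A$ is the constant of Lemma 6, for a degree bound $e$ depending only on $\Delta$.

Starting from $v$, vary the first coordinate. By Lemma 6(b), at least $|H_1|/(2g)$ choices in $u_1H_1$ keep the point in $U$ with class $C$. For each resulting point, vary the second coordinate in the same way, and continue. At every step the coordinate line contains a point of $U$, so $\Delta$ does not vanish identically on it and the lemma applies.

After $r$ steps, a proportion at least $(2g)^{-r}$ of $\prod_iu_iH_i$ consists of points of $U$ with class $C$. The map $\mathbf n\mapsto a^{\mathbf n}\bmod\mathfrak p$ sends $\mathbf b+M\mathbb Z^r$ onto $\prod_iu_iH_i$, and its fibres are periodic sets of equal density. This proves the claim and Theorem 4. ∎
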